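\documentclass[12pt,letterpaper]{article}

\usepackage{fullpage}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amssymb,amsthm}
\usepackage{cite}
\usepackage[small]{titlesec}

\let\eps\varepsilon
\newcommand{\RR}{\mathbb{R}}
\newcommand{\pts}{\mathcal{P}}
\newcommand{\hyp}{\mathcal{H}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{example}{Example}[section]

\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Near-linear bounds for closest pairs in three dimensions\\ and for the complexity of 4-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that among $N$ red and blue points in $\RR^3$, the smallest red-blue distance occurs $O(N^{1+\eps})$ times. We also show that a four-dimensional convex polytope with $N$ vertices and facets has $O(N^{1+\eps})$ faces, so its fatness is $N^{o(1)}$. In both problems the previous exponent was $4/3$, and the new exponent is optimal. The proof projects the facets to convex polygons in the plane, and then rules out both many polygons that cross and many polygons that nearly coincide.
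\end{abstract}

\section{Introduction}
Our goal is to establish the following two bounds.

\begin{thm}\label{distThm}
Consider $N$ points in $\RR^3$, each colored red or blue, and suppose that every red-blue pair has distance at least one. Then $O_\eps(N^{1+\eps})$ red-blue pairs have distance exactly one.
\end{thm}

\begin{thm}\label{polytopeThm}
A four-dimensional convex polytope with $f_0$ vertices and $f_3$ facets has $O_\eps\big((f_0+f_3)^{1+\eps}\big)$ edges, two-dimensional faces, and vertex-facet incidences.
\end{thm}

The previous exponent in both theorems was $4/3$, by work of Edelsbrunner and Sharir \cite{ES} from 1991. Clearly neither exponent can be smaller than one.

We first describe where these problems come from. Erd\H{o}s \cite{E} showed that $N$ points in $\RR^3$ can span $\Omega(N^{4/3}\log\log N)$ unit distances, and the exponent $4/3$ is believed to be correct. Clarkson, Edelsbrunner, Guibas, Sharir, and Welzl \cite{CEGSW} proved an upper bound slightly larger than $N^{3/2}$. This was sharpened to $O(N^{3/2})$ in \cite{KMSS,Z1}, and Zahl \cite{Z2} then obtained $O(N^{295/197+\eps})$. Each of these proofs begins by cutting space into cells that a typical sphere rarely enters. As Zahl emphasizes, this strategy seldom reaches the conjectured exponent, except for points and lines.

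Theorem \ref{distThm} concerns the case of the unit distance problem in which the unit spheres have no points inside them. Edelsbrunner and Sharir \cite{ES} exploited this emptiness to obtain the bound $O(N^{4/3})$. In \cite{EP}, Edelsbrunner and Pach single out the question as a potentially simpler version of the unit distance problem that has nevertheless stayed open, and they record $O(N^{4/3})$ as the best known bound. Theorem \ref{distThm} determines its exponent. We do not obtain a new bound for the unrestricted unit distance problem.

After lifting to a paraboloid, empty spheres in $\RR^3$ become supporting hyperplanes in $\RR^4$. This connects the question to a central problem about four-dimensional polytopes. If such a polytope has $f_i$ faces of dimension $i$, then its \emph{fatness} is $(f_1+f_2)/(f_0+f_3)$. Eppstein, Kuperberg, and Ziegler \cite{EKZ} introduced this parameter, and Ziegler \cite{Zi1} identified its size as the key to describing the possible vectors $(f_0,f_1,f_2,f_3)$. The bound from \cite{ES} shows that fatness is $O(N^{1/3})$, where $N=f_0+f_3$. In the other direction, Ziegler \cite{Zi2} constructed polytopes with fatness arbitrarily close to $9$, and \cite{EKZ} contains strongly regular cell decompositions of the $3$-sphere whose fatness grows like a power of their size. Theorem \ref{polytopeThm} shows that such growth is impossible for convex polytopes. It does not decide whether fatness is bounded.

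Both theorems follow from a near-optimal bound for the incidence problem studied in \cite{ES}.

\begin{thm}\label{mainThm}
Let $\pts\subset\RR^4$ be a finite set of points, no three of which are collinear. Let $\hyp$ be a finite set of hyperplanes, where each $y\in\hyp$ is the zero set of an affine function $F_y$ that is non-negative on $\pts$. Suppose that every three of the functions $F_y$ are linearly independent. If $N=|\pts|+|\hyp|\geq 4$, then the number of point-hyperplane incidences is at most
$$
N\exp\Big(O\big((\log N)^{3/4}(\log\log N)^{1/2}\big)\Big).
$$
In particular, it is $O_\eps(N^{1+\eps})$ for each $\eps>0$.
\end{thm}

The proof uses no earlier incidence theorems. We project $\RR^4$ to the plane, so that the points on each hyperplane determine a convex polygon, and we order the hyperplanes by one of their slopes. The second divided difference of three of the functions $F_y$ then depends only on the two planar coordinates. This is the one place where the dimension enters, and it yields two restrictions on the polygons.

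In Section \ref{crossSec} we show that two similarly placed points cannot each lie on a fan of thirteen polygons that cross one another. In Section \ref{coherentSec} we consider the opposite situation, where the polygons nearly coincide. We show that they cannot have many incidences in each of a large number of vertical slabs. In Section \ref{proofSec} we show that a densest counterexample to Theorem \ref{mainThm} would violate one of these restrictions. This last step is similar in spirit to the density increment arguments used for ordered graphs by Kor\'andi, Tardos, Tomon, and Weidert \cite{KTTW}. The binary tree in Section \ref{coherentSec} is borrowed from range searching.

We finish with two examples that limit how far Theorem \ref{mainThm} can be improved.

\begin{example}
The theorem fails in $\RR^5$. Take $n$ points and $n$ lines in the plane with $\Omega(n^{4/3})$ incidences. Send each point $(a,b)$ to $(a,b,a^2,ab,b^2)$. The square of the equation of a line becomes an affine function on $\RR^5$ that is non-negative at all of these points. The incidences are preserved, and both general position hypotheses hold.
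\end{example}

\begin{example}
The bound in Theorem \ref{mainThm} cannot be replaced by $O(N)$. For each even $k\geq4$, Ziegler \cite{Zi2} constructed a projection to $\RR^4$ of a deformed product of $k$ polygons, each with $k$ sides, in which all $k^k$ vertices and all $k^k$ copies of the factors remain faces. Choose a supporting hyperplane that exposes each of these polygons. This gives $k^{k+1}=\Omega(N\log N/\log\log N)$ incidences, where $N=2k^k$.
\end{example}

\section{Preliminaries}
\subsection{Notation}\label{notationSec}
Logarithms have base two. Until Section \ref{appSec}, the sets $\pts$ and $\hyp$ are as in Theorem \ref{mainThm}.

We begin by choosing coordinates. Identify each point $x$ with the vector $(1,x)\in\RR^5$ and each $F_y$ with a linear functional on $\RR^5$. Any three or fewer of these vectors are linearly independent, and the same is true of the functionals. Choose a generic basis of $\RR^5$ close to the standard one. For every set of at most three of the vectors, or of the functionals, all maximal minors in this basis are non-zero. After multiplying the vectors and functionals by positive scalars, we can write $x=(1,s,p,u,z)$ and
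\begin{equation}\label{formOfF}
F_y(x)=\pm z+\delta_yu+q_yp+\alpha_ys+\beta_y.
\end{equation}
We treat the hyperplanes with each sign separately, replacing $z$ by $-z$ if necessary. At the cost of a factor of two in the final bound, we can therefore assume that the sign in \eqref{formOfF} is always positive.

Define $\pi(x)=(s,p)$. We regard $s$ as the horizontal coordinate and $p$ as the vertical coordinate. The non-vanishing of the minors gives the following.
\begin{itemize}
\item The points $\pi(x)$ have distinct $s$-coordinates, and no three are collinear.
\item The points $(\delta_y,q_y)$ have distinct $\delta$-coordinates, and no three are collinear.
\end{itemize}
A sequence of hyperplanes is \emph{in order} if the corresponding values of $\delta$ are strictly increasing or strictly decreasing.

We can assume that each hyperplane contains a point of $\pts$. Let $K_y\subset\RR^2$ be the convex hull of $\pi(\pts\cap y)$. The lower boundary of $K_y$ is the graph of a convex piecewise linear function $g_y$, defined on a closed interval. An incidence $(x,y)$ is a \emph{lower incidence} if $\pi(x)$ lies on this graph and is not one of its endpoints. Since no three projected points are collinear, $\pi(x)$ is then a corner of the graph. Upper incidences are defined in the same way, using the upper boundary.

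\subsection{Second differences}
For distinct $a,b,c\in\hyp$, define the second divided difference
$$
T_{abc}=\frac{F_a}{(\delta_a-\delta_b)(\delta_a-\delta_c)}+\frac{F_b}{(\delta_b-\delta_a)(\delta_b-\delta_c)}+\frac{F_c}{(\delta_c-\delta_a)(\delta_c-\delta_b)}.
$$
The terms $z+\delta_yu$ from \eqref{formOfF} cancel. We can thus regard $T_{abc}$ as an affine function of $(s,p)$. The coefficient of $p$ is non-zero, because the three points $(\delta_y,q_y)$ are not collinear. We call $T_{abc}$ \emph{rising} if this coefficient is positive.

\begin{lem}\label{TLem}
Let $a,b,c$ be in order.
\begin{itemize}
\item[(i)] We have $T_{abc}\geq0$ on $K_b$.
\item[(ii)] If $x\in\pts\cap a\cap c$, then $T_{abc}(\pi(x))\leq0$.
\item[(iii)] If $x\in\pts\cap a\cap c$ and $(x,b)$ is a lower incidence, then $T_{abc}$ is rising, and its zero set is a line that supports the graph of $g_b$ at $\pi(x)$.
\item[(iv)] If $a,b,c,d$ are in order, then each of $T_{abd}$ and $T_{acd}$ is a linear combination of $T_{abc}$ and $T_{bcd}$ with positive coefficients.
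\end{itemize}
\end{lem}
\begin{proof}
In the definition of $T_{abc}$, the coefficients of $F_a$ and $F_c$ are positive and the coefficient of $F_b$ is negative. Since these three functions are non-negative on $\pts$, we obtain (i) and (ii).

In the setting of (iii), the function $T_{abc}$ vanishes at $\pi(x)$ and is non-negative on $K_b$. The set $K_b$ contains points directly above $\pi(x)$, so $T_{abc}$ is rising.

For (iv), we have
$$
(\delta_d-\delta_a)T_{abd}=\frac{F_d-F_b}{\delta_d-\delta_b}-\frac{F_b-F_a}{\delta_b-\delta_a}=(\delta_c-\delta_a)T_{abc}+(\delta_d-\delta_c)T_{bcd}.
$$
Reversing the sequence gives the statement for $T_{acd}$.
\end{proof}

\begin{lem}\label{lowerLem}
All but at most $2N$ incidences are lower or upper incidences.
\end{lem}
\begin{proof}
At each point, discard the incidences with the smallest and largest value of $\delta$. On each hyperplane, discard the incidences with the smallest and largest value of $s$. If $(x,b)$ remains, then there are $a,c\in\hyp$ containing $x$ with $a,b,c$ in order. By Lemma \ref{TLem}(i), the zero set of $T_{abc}$ is a non-vertical line that supports $K_b$ at $\pi(x)$.
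\end{proof}

Replacing $p$ by $-p$ exchanges upper and lower incidences, so it suffices to count the latter.

\subsection{Slabs}
A \emph{wall} is a vertical line that misses $\pi(\pts)$. We identify a wall with its $s$-coordinate. A \emph{slab} is the open region between two walls $L<R$. We say that $x\in\pts$ lies in a slab if $\pi(x)$ does, and that $y\in\hyp$ \emph{spans} the slab if $L$ and $R$ are in the domain of $g_y$.

If a wall $w$ is in the domain of $g_y$, then $g_y$ is differentiable at $w$. We write
$$
\tau_{y,w}(s)=g_y(w)+g_y^\prime(w)(s-w)
$$
for its tangent line there.

\section{Polygons that cross}\label{crossSec}
Throughout this section we fix a slab with walls $L<R$. Suppose that $(x,y)$ is a lower incidence, that $x$ lies in the slab, and that $y$ spans it. Let $\sigma_x^-(y)$ be the slope of the segment from $(L,g_y(L))$ to $\pi(x)$, and let $\sigma_x^+(y)$ be the slope of the segment from $\pi(x)$ to $(R,g_y(R))$. Since $\pi(x)$ is a corner, we have $\sigma_x^-(y)<\sigma_x^+(y)$. Every line that supports the graph of $g_y$ at $\pi(x)$ has slope in $[\sigma_x^-(y),\sigma_x^+(y)]$.

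\begin{defn}
Let $x$ lie in the slab. A \emph{fan} at $x$ is a sequence $y_1,\ldots,y_{13}$ of hyperplanes that are in order and span the slab, so that each $(x,y_i)$ is a lower incidence and
\begin{equation}\label{fanEqn}
\sigma_x^+(y_i)\leq\sigma_x^-(y_{i+1}),\qquad i=1,\ldots,12.
\end{equation}
\end{defn}

Along a fan, the heights $g_{y_i}(R)$ strictly increase and the heights $g_{y_i}(L)$ strictly decrease.

\begin{defn}
Two fans $(y_i)$ and $(y_i^\prime)$ \emph{interlace} if for all $i<k$, all $a\in\{y_i,y_i^\prime\}$, and all $b\in\{y_k,y_k^\prime\}$, we have
$$
g_a(R)\leq g_b(R),\qquad g_a(L)\geq g_b(L),
$$
and $\delta_b-\delta_a$ is non-zero, with a sign that does not depend on these choices.
\end{defn}

\begin{lem}\label{fanLem}
Fans at distinct points of the slab cannot interlace.
\end{lem}
\begin{proof}
Suppose that $(y_i)$ and $(y_i^\prime)$ are interlacing fans at distinct points $x$ and $x^\prime$. We claim that
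\begin{equation}\label{belowClaim}
\pi(x^\prime)\ \textrm{lies on or below the graph of}\ g_{y_i}\quad\textrm{for}\ 5\leq i\leq 8.
\end{equation}
Fix such an $i$. The following six hyperplanes are in order:
$$
a=y_{i-4},\quad v=y^\prime_{i-3},\quad b=y_i,\quad c=y_{i+1},\quad w=y^\prime_{i+4},\quad d=y_{i+5}.
$$

We first show that $T_{bcw}$ is rising. By Lemma \ref{TLem}(iii), $T_{bcd}$ is rising and its zero set $\ell$ supports the graph of $g_c$ at $\pi(x)$. By \eqref{fanEqn}, the slope of $\ell$ is at most $\sigma_x^+(y_{i+1})<\sigma_x^-(y_{i+3})$. Hence $(L,g_{y_{i+3}}(L))$ lies strictly below $\ell$. Since the fans interlace, so does the point $P=(L,g_w(L))$. Thus $T_{bcd}(P)<0$. On the other hand $P\in K_w$, so $T_{cwd}(P)\geq0$. Lemma \ref{TLem}(iv), applied to $b,c,w,d$, now gives
$$
T_{bcw}(P)<0.
$$
The point $(L,g_c(L))$ lies on or above $\ell$, and so it is directly above $P$. It belongs to $K_c$, where $T_{bcw}\geq0$. We conclude that $T_{bcw}$ is rising.

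The same argument at the right wall shows that $T_{vbc}$ is rising. Indeed, the zero set of the rising function $T_{abc}$ supports the graph of $g_b$ at $\pi(x)$, and its slope is at least $\sigma_x^-(y_i)>\sigma_x^+(y_{i-2})$. Since $g_v(R)\leq g_{y_{i-2}}(R)$, the point $Q=(R,g_v(R))$ satisfies $T_{abc}(Q)<0$. We also have $T_{avb}(Q)\geq0$, so Lemma \ref{TLem}(iv) gives $T_{vbc}(Q)<0$. Finally, $T_{vbc}\geq0$ at the point $(R,g_b(R))$, which is directly above $Q$.

Apply Lemma \ref{TLem}(iv) to $v,b,c,w$. We find that $T_{vbw}$ is rising. This function is non-negative on $K_b$. It is non-positive at $\pi(x^\prime)$, because $x^\prime\in v\cap w$. This proves \eqref{belowClaim}. The same statement holds with the two fans exchanged.

We can assume that $\pi(x)$ is to the left of $\pi(x^\prime)$. Let $h$ be the affine function of $s$ whose graph contains both points. By \eqref{belowClaim} and the convexity of $g_{y_5}$, the slope of $h$ is at most $\sigma_x^+(y_5)<\sigma_x^-(y_7)$. Therefore
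$$
h(L)>g_{y_7}(L)\geq g_{y_8^\prime}(L).
$$
But $\pi(x)$ lies on or below the graph of $g_{y_8^\prime}$, and hence on or below the segment from $(L,g_{y_8^\prime}(L))$ to $\pi(x^\prime)$. This gives $h(L)\leq g_{y_8^\prime}(L)$, which is a contradiction.
\end{proof}

\section{Polygons that nearly coincide}\label{coherentSec}
Let $I_1,\ldots,I_j$ be disjoint slabs, listed from left to right, and let $L_i<R_i$ be the walls of $I_i$.

\begin{defn}
A set $Y\subset\hyp$ is \emph{coherent} on $I_1,\ldots,I_j$ if each of its members spans each of these slabs, and
\begin{equation}\label{coherentEqn}
\tau_{y,L_i}(R_i)<g_{y^\prime}(R_i),\qquad \tau_{y,R_i}(L_i)<g_{y^\prime}(L_i)
\end{equation}
for all $y,y^\prime\in Y$ and all $1\leq i\leq j$.
\end{defn}

Informally, the graphs in a coherent set are closer to one another than they are to their own tangent lines. As a result, a line cannot separate one of them from much of another.

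\begin{lem}\label{fourSlabsLem}
Let $Y$ be coherent on $I_1,\ldots,I_j$ and let $y,y^\prime\in Y$. Let $T$ be an affine function of $(s,p)$ that is non-negative on $K_{y^\prime}$, and in which the coefficient of $p$ is non-zero. Then at most four of the slabs contain a point of the graph of $g_y$ at which $T\leq0$.
\end{lem}
\begin{proof}
Let $1<i<j$ and let $a,b\in Y$. We first show that every point $P\in I_i$ on the graph of $g_a$ lies strictly below the segment $S_{b,i}$ that joins
$$
\big(L_{i-1},g_b(L_{i-1})\big)\quad\textrm{and}\quad\big(R_{i+1},g_b(R_{i+1})\big).
$$
Let $\ell$ be an affine function whose graph supports the graph of $g_a$ at $P$. By convexity and \eqref{coherentEqn},
$$
\ell(R_{i+1})\leq\tau_{a,L_{i+1}}(R_{i+1})<g_b(R_{i+1}),\qquad
\ell(L_{i-1})\leq\tau_{a,R_{i-1}}(L_{i-1})<g_b(L_{i-1}).
$$
Thus the graph of $\ell$ passes strictly below $S_{b,i}$, and in particular so does $P$.

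Suppose the coefficient of $p$ in $T$ is negative. Since $T\geq0$ on $S_{y^\prime,i}\subset K_{y^\prime}$, we have $T>0$ on the part of the graph of $g_y$ in $I_i$, for each $1<i<j$. This leaves only two slabs.

Suppose instead that the coefficient is positive. Assume that $T\leq0$ at points of the graph of $g_y$ in $I_k$ and $I_{k^\prime}$, where $k^\prime\geq k+4$. By convexity, $T\leq0$ on the part of the graph between these two points, and hence on $S_{y,k+2}$. The part of the graph of $g_{y^\prime}$ in $I_{k+2}$ lies strictly below this segment, so $T<0$ there. This contradicts the hypothesis on $T$.
\end{proof}

For $0<\eps\leq1/2$, define $\lambda=\log(8/\eps)$.

\begin{lem}\label{coherentLem}
Let $0<\eps\leq1/2$, and let $m,n,D$ be positive integers with $\log n\geq4\lambda/\eps$. Let $X\subset\pts$ be a set of at most $m$ points, and let $Y$ be a set of at most $n$ hyperplanes that is coherent on $I_1,\ldots,I_j$. Suppose that each $y\in Y$ has at least $D$ lower incidences with points of $X$ in each of these slabs, and that
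$$
D|Y|\geq mn^{\eps}.
$$
Then $j\leq32\lambda/\eps$.
\end{lem}
\begin{proof}
Keep exactly $D$ of these incidences for each $y\in Y$ and each slab. Each slab now has $W=D|Y|$ incidences. Form a binary tree of depth at most $2\log n$ whose leaves are the elements of $Y$, listed by increasing $\delta$.

Let $\nu$ be an internal node. Let $b$ be the last leaf in its left subtree and let $c$ be the first leaf in its right subtree. For every other leaf $y$ below $\nu$, define
$$
T_{\nu,y}=\begin{cases}T_{ybc}&\textrm{if $y$ is in the left subtree},\\ T_{bcy}&\textrm{if $y$ is in the right subtree}.\end{cases}
$$
We say that $\nu$ \emph{charges} a kept incidence $(x,y)$ if $T_{\nu,y}$ is defined and $T_{\nu,y}(\pi(x))\leq0$. We will count the charges in two ways.

The function $T_{\nu,y}$ is non-negative on $K_b$ or on $K_c$. By Lemma \ref{fourSlabsLem}, $\nu$ charges at most $4D$ incidences of $y$. Each leaf has at most $2\log n$ ancestors, so there are at most
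\begin{equation}\label{upperCharges}
8W\log n
\end{equation}
charges in total.

For the lower bound, fix a point $x$ with $k_x\geq1$ kept incidences. Let $l_\nu$ and $r_\nu$ be the numbers of these incidences whose hyperplanes lie in the left and right subtrees of $\nu$. Suppose that $a\neq b$ and $d\neq c$ are two such hyperplanes, in the left and right subtree respectively. Then $T_{abd}(\pi(x))\leq0$ by Lemma \ref{TLem}(ii). By Lemma \ref{TLem}(iv), $\nu$ charges at least one of $(x,a)$ and $(x,d)$. It follows that $\nu$ charges at least $\min(l_\nu,r_\nu)-1$ incidences at $x$. Exactly $k_x-1$ nodes have $\min(l_\nu,r_\nu)\geq1$. Hence the number of charges at $x$ is at least
\begin{equation}\label{chargesAtX}
M_x-k_x,\qquad\textrm{where}\quad M_x=\sum_\nu\min(l_\nu,r_\nu).
\end{equation}

To bound $M_x$ from below, we use the binary entropy function $H$. By the concavity of the logarithm,
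$$
H(\theta)\leq\lambda\theta+\log(1+2^{-\lambda})\leq\lambda\theta+\eps/4,\qquad 0\leq\theta\leq1.
$$
Taking $\theta=\min(l_\nu,r_\nu)/(l_\nu+r_\nu)$, and using the convention $0\log0=0$, we obtain
$$
(l_\nu+r_\nu)\log(l_\nu+r_\nu)-l_\nu\log l_\nu-r_\nu\log r_\nu\leq\lambda\min(l_\nu,r_\nu)+\frac{\eps}{4}(l_\nu+r_\nu).
$$
When we sum over $\nu$, the left side telescopes. Since $\sum_\nu(l_\nu+r_\nu)\leq2k_x\log n$, we get
\begin{equation}\label{entropyEqn}
k_x\log k_x\leq\lambda M_x+\frac{\eps}{2}k_x\log n.
\end{equation}

Now sum over the points $x$ in one slab. We have $\sum k_x=W$, so by convexity
$$
\sum k_x\log k_x\geq W\log(W/m)\geq\eps W\log n.
$$
By \eqref{chargesAtX} and \eqref{entropyEqn}, the number of charges in this slab is at least
$$
\frac{\eps}{2\lambda}W\log n-W\geq\frac{\eps}{4\lambda}W\log n.
$$
There are $j$ slabs, and comparison with \eqref{upperCharges} completes the proof.
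\end{proof}

\section{Incidences between points and supporting hyperplanes}\label{proofSec}
Fix $0<\eps\leq1/2$, and recall that $\lambda=\log(8/\eps)$. We will divide the points into $r$ slabs and the hyperplanes into $t$ groups, where $t$ is much larger than $r$. Specifically, define
\begin{equation}\label{params}
\begin{gathered}
j=\lfloor32\lambda/\eps\rfloor+1,\qquad r=\big\lceil(20(j+1))^{1/\eps}\big\rceil,\qquad t=\big\lceil(20000\,r)^{1/\eps}\big\rceil,\\
A=\max\Big(10^{1/\eps}rt^{39},\ \ 12\eps^{-1}r(rt^2)^j,\ \ 2^{4\lambda/\eps}\Big).
\end{gathered}
\end{equation}
For $X\subset\pts$ and $Y\subset\hyp$, let $E(X,Y)$ be the number of lower incidences in $X\times Y$. The polygons $K_y$ and functions $g_y$ will always be those defined by the full set $\pts$.

\begin{prop}\label{mainProp}
For all $X\subset\pts$ and $Y\subset\hyp$, we have
$$
E(X,Y)\leq A\,(|X|+|Y|)(|X||Y|)^\eps.
$$
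\end{prop}

The next four subsections prove this proposition.

\subsection{A densest counterexample}
Choose non-empty sets $X\subset\pts$ and $Y\subset\hyp$ that maximize
$$
\rho=\frac{E(X,Y)}{(|X|+|Y|)(|X||Y|)^\eps},
$$
and suppose that $\rho>A$. Write $m=|X|$, $n=|Y|$, and $E=E(X,Y)$. Since $A(m+n)<E\leq mn$, both $m$ and $n$ are larger than $A$. In particular they are larger than $r$ and $t$. For the rest of the proof, ``incidence'' means a lower incidence in $X\times Y$.

The maximality of $\rho$ forces the incidences at a typical point or hyperplane to be spread out.

\begin{lem}\label{spreadLem}
Let $k,h\geq1$. Consider disjoint subsets of $X$, each of size at most $2m/h$, and let each $y\in Y$ select at most $k$ of them. Then at most $2kh^{-\eps}E$ incidences $(x,y)$ have $x$ in a subset selected by $y$. The same is true with the roles of $X$ and $Y$ exchanged.
\end{lem}
\begin{proof}
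Let $m_i$ be the size of the $i$-th subset, and let $n_i$ be the number of hyperplanes that select it. Then $\sum(m_i+n_i)\leq k(m+n)$. The number of incidences in question is at most
$$
\sum_i\rho(m_i+n_i)(m_in_i)^\eps\leq\rho k(m+n)(2mn/h)^\eps\leq2kh^{-\eps}E.\qedhere
$$
\end{proof}

\subsection{Slabs and groups}
Choose at most $r$ consecutive slabs that together contain $X$, with at most $\lceil m/r\rceil\leq2m/r$ points of $X$ in each.

List the hyperplanes in $Y$ by increasing $\delta$. Cut this list into at most $t$ consecutive blocks of size at most $2n/t$, which we call \emph{$\delta$-groups}.

Next, for each wall $w$ of our slabs, list the hyperplanes $y\in Y$ for which $g_y(w)$ is defined by increasing $g_y(w)$, breaking ties arbitrarily. Cut this list into at most $t$ consecutive blocks of size at most $2n/t$, which we call \emph{$w$-groups}. Let $\mu_w(y)$ be the minimum of $g_{y^\prime}(w)$ over all $y^\prime$ in the $w$-group of $y$.

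Suppose that $y$ spans a slab $I$ with walls $L<R$. We say that $y$ is
\begin{itemize}
\item \emph{right-thin} in $I$ if $\tau_{y,L}(R)\geq\mu_R(y)$;
\item \emph{left-thin} in $I$ if $\tau_{y,R}(L)\geq\mu_L(y)$;
\item \emph{thick} in $I$ if neither inequality holds.
\end{itemize}
An incidence $(x,y)$ is \emph{thin} if $y$ is left-thin or right-thin in the slab containing $x$.

\subsection{Thin incidences}
\begin{lem}\label{thinLem}
There are at most $E/5$ thin incidences.
\end{lem}
\begin{proof}
Let $x\in X$ lie in the slab with walls $L<R$. Among the hyperplanes that have a thin incidence with $x$, choose a maximal set $Y_x$ in which no two members share a $\delta$-group, an $L$-group, or an $R$-group. Call $x$ \emph{exceptional} if $|Y_x|>288$.

We claim that if $x$ is exceptional, then $Y_x$ contains a fan at $x$. At least $145$ members of $Y_x$ are right-thin, or at least $145$ are left-thin. Suppose that $a$ and $b$ are right-thin members, and that the $R$-group of $a$ precedes that of $b$. The line through $(L,g_b(L))$ and $\pi(x)$ meets the wall $R$ at height at least
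$$
\tau_{b,L}(R)\geq\mu_R(b)\geq g_a(R).
$$
Hence $\sigma_x^+(a)\leq\sigma_x^-(b)$. In the same way, if $a$ and $b$ are left-thin and the $L$-group of $a$ precedes that of $b$, then $\sigma_x^+(b)\leq\sigma_x^-(a)$. In either case we obtain $145$ hyperplanes for which the intervals $[\sigma_x^-,\sigma_x^+]$ have disjoint interiors. List them according to the order of these intervals. Since $145=12^2+1$, the Erd\H{o}s--Szekeres theorem gives a subsequence of length $13$ along which $\delta$ is monotone. This is the desired fan.

For each exceptional point, fix such a fan. Record the slab containing the point, together with the three groups of each of the $13$ members of the fan. There are at most $rt^{39}$ possible records. Different members of a fan lie in different groups, and groups are consecutive blocks of sorted lists. Thus two fans with the same record interlace. By Lemma \ref{fanLem}, there are at most $rt^{39}\leq10^{-1/\eps}m$ exceptional points. By the maximality of $\rho$, these points have at most
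$$
\rho(m+n)\big(10^{-1/\eps}mn\big)^\eps=E/10
$$
incidences.

Now suppose that $x$ is not exceptional. Since $Y_x$ is maximal, every hyperplane that has a thin incidence with $x$ lies in one of at most $288$ $\delta$-groups, $288$ $L$-groups, or $288$ $R$-groups. Apply Lemma \ref{spreadLem} once to the $\delta$-groups, and once to each of the two walls of each slab. The number of thin incidences at non-exceptional points is at most
$$
(2r+1)\cdot576\,t^{-\eps}E\leq E/10.\qedhere
$$
\end{proof}

\subsection{Thick incidences}
For each $y\in Y$, list the slabs in which $y$ is thick, in decreasing order of the number of incidences that $y$ has there. Let $y$ select the first $j-1$ slabs on this list, or all of them if there are fewer. Let it also select each slab that contains an endpoint of the graph of $g_y$. These include all slabs in which $y$ has an incidence but which it does not span. By Lemma \ref{spreadLem}, the selected slabs account for at most $2(j+1)r^{-\eps}E\leq E/10$ incidences. After removing these and the thin incidences, at least $E/2$ incidences remain.

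Let $Y_1$ be the set of hyperplanes with a remaining incidence. For $y\in Y_1$, let $D_y\geq1$ be the number of incidences of $y$ in the $j$-th slab on its list. Then $y$ has at most $rD_y$ remaining incidences, so
\begin{equation}\label{sumDy}
\sum_{y\in Y_1}D_y\geq\frac{E}{2r}.
\end{equation}

Classify the hyperplanes $y\in Y_1$ according to the following data:
\begin{itemize}
\item the set formed by the first $j$ slabs on the list of $y$;
\item the group of $y$ at each wall of these slabs;
\item the power of two $D$ with $D\leq D_y<2D$.
\end{itemize}
There are at most $1+\log m\leq3m^\eps/\eps$ choices for $D$, and at most $(rt^2)^j$ choices for the other data. By \eqref{sumDy} and \eqref{params}, some class $Y_2$ satisfies
$$
D|Y_2|\geq\frac{\eps E}{12r(rt^2)^jm^\eps}\geq\frac{E}{Am^\eps}\geq mn^\eps.
$$

Each $y\in Y_2$ has at least $D$ incidences in each of the $j$ slabs of this class (here we count all incidences, including those removed above). Let $L<R$ be the walls of one of these slabs, and let $y,y^\prime\in Y_2$. Since $y$ is thick in this slab and has the same groups as $y^\prime$,
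$$
\tau_{y,L}(R)<\mu_R(y)\leq g_{y^\prime}(R),\qquad \tau_{y,R}(L)<\mu_L(y)\leq g_{y^\prime}(L).
$$
Thus $Y_2$ is coherent on these $j$ slabs. We also have $\log n\geq\log A\geq4\lambda/\eps$. Lemma \ref{coherentLem} now gives $j\leq32\lambda/\eps$, contrary to \eqref{params}. This proves Proposition \ref{mainProp}.

\subsection{Choosing $\eps$}
We can now prove Theorem \ref{mainThm}. From \eqref{params} we have
$$
j=O\big(\eps^{-1}\log(1/\eps)\big),\qquad \log r=O\big(\eps^{-1}\log(1/\eps)\big),\qquad \log t=O\big(\eps^{-2}\log(1/\eps)\big),
$$
and hence $\log A=O\big(\eps^{-3}\log^2(1/\eps)\big)$. Combine Proposition \ref{mainProp} with Lemma \ref{lowerLem} and the reduction in Section \ref{notationSec}. For every $0<\eps\leq1/2$, the total number of point-hyperplane incidences is at most
$$
N\exp\Big(O\big(\eps\log N+\eps^{-3}\log^2(1/\eps)\big)\Big).
$$
We can assume that $N$ is large. The choice $\eps=(\log\log N)^{1/2}(\log N)^{-1/4}$ then gives Theorem \ref{mainThm}.

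\section{Distances in $\RR^3$ and polytopes in $\RR^4$}\label{appSec}
For $x\in\RR^3$, let $\hat x=(x,|x|^2)\in\RR^4$. These points lie on a strictly convex paraboloid, so no three are collinear. For $b\in\RR^3$ and $d>0$, the expression
\begin{equation}\label{liftEqn}
|x-b|^2-d^2=|x|^2-2b\cdot x+|b|^2-d^2
\end{equation}
is an affine function of $\hat x$.

\begin{proof}[Proof of Theorem \ref{distThm}]
Let $\pts$ be the set of lifts of the red points. For each blue point $b$, consider the function \eqref{liftEqn} with $d=1$. It is non-negative on $\pts$, and it vanishes exactly at the lifts of the red points at distance one from $b$. A linear dependence among three of these functions would make the corresponding points $\hat b$ collinear. Theorem \ref{mainThm} therefore applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polytopeThm}]
No three vertices of a polytope are collinear. The affine functions that define its facets span distinct extreme rays of a pointed cone, namely the cone of affine functions that are non-negative on the polytope. Hence every three of them are linearly independent. By Theorem \ref{mainThm}, the number $f_{03}$ of vertex-facet incidences is $O_\eps\big((f_0+f_3)^{1+\eps}\big)$.

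A facet with $v$ vertices has fewer than $3v$ edges and fewer than $2v$ two-dimensional faces. Each edge lies in at least three facets, and each two-dimensional face lies in two. Thus $f_1\leq f_{03}$ and $f_2\leq f_{03}$.
\end{proof}

The random sampling method of Clarkson and Shor \cite{CS} extends Theorem \ref{distThm} to unit spheres that are nearly empty.

\begin{cor}
Consider $m$ points and $n$ unit spheres in $\RR^3$, and suppose that each sphere has fewer than $k$ of the points strictly inside it. Then the number of point-sphere incidences is $O_\eps\big((m+kn)(m+n)^\eps\big)$.
\end{cor}
\begin{proof}
We can assume $k\geq2$. Keep each point independently with probability $1/k$, and keep the spheres that have no kept point strictly inside them. Each incidence survives with probability at least $k^{-1}(1-1/k)^{k-1}\geq1/(ek)$. By the proof of Theorem \ref{distThm}, the expected number of surviving incidences is $O_\eps\big((m/k+n)(m+n)^\eps\big)$.
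\end{proof}

The spheres in Theorem \ref{mainThm} need not have equal radii, and they may enclose the points instead of avoiding them. This gives a near-optimal bound for furthest neighbors.

\begin{cor}
Consider $n$ points in $\RR^3$, no three of which are collinear. Then there are $O_\eps(n^{1+\eps})$ ordered pairs $(b,x)$ of these points in which $x$ is at the greatest distance from $b$.
\end{cor}
\begin{proof}
For each point $b$, let $d$ be the greatest distance from $b$ to the other points, and take the negative of \eqref{liftEqn}. This function is non-negative at all of the lifted points. A linear dependence among three such functions would make their centers collinear. The result now follows from Theorem \ref{mainThm}.
\end{proof}

\end{document}
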